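\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\poly}{\operatorname{poly}}

\title{Multiterminal Network Unreliability on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karp and Luby (1985) gave a Monte Carlo algorithm for the probability that
random edge failures disconnect a set of terminals in a planar graph. Its
running time is guaranteed to be polynomial only when few edges are expected to
fail. When every vertex is a terminal, later work removed both this restriction
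and planarity. For two terminals, however, the problem is \#BIS-hard in general
graphs (Feng, Fu, and Guo, 2026). We give a fully polynomial randomized
approximation scheme (FPRAS) for the planar problem, with arbitrary terminals
and arbitrary failure probabilities. The result extends to undirected graphs on
every fixed surface, and to directed planar networks in which vertices also fail.

The main new ingredient is a comparison between percolation in a graph and in a
covering space of that graph. The two can differ by an exponential factor. We
show that, for suitable covers of the dual of the network, they differ by only a
polynomial factor. This reduces unreliability to two-terminal
\emph{reliability}, for which an FPRAS is known.
\end{abstract}

\section{Introduction}

An instance of the multiterminal unreliability problem consists of a graph
$G=(V,E)$ with $n$ vertices and $m$ edges, a set $K\subseteq V$ of terminals,
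and a failure probability $p_e$ for each edge. Edges fail independently, and we
want the probability that some two terminals become disconnected. Computing it
exactly is \#P-hard~\cite{Valiant79}, even for two terminals in a planar
graph~\cite{Provan86}. One therefore asks for an FPRAS: an algorithm that runs
in time polynomial in the input length and $1/\eps$, and returns a
$(1\pm\eps)$-approximation with probability at least $3/4$. The hard instances
are those with an exponentially small answer, where direct simulation never
sees a failure.

This was one of the first problems studied in randomized approximate counting.
Karp and Luby~\cite{KarpLuby85} gave an algorithm for planar graphs that is
efficient when the expected number of failed edges is $O(\log n)$. Later
progress concentrated on the all-terminal case $K=V$. Karger~\cite{Karger99}
obtained an FPRAS for this case in all graphs. For constant $\eps$ and a common
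failure probability, the running time then fell to $n^{3+o(1)}$~\cite{HarrisS18},
to $\tO(n^2)$~\cite{Karger20}, to $m^{1+o(1)}+\tO(n^{1.5})$ in the work of Cen,
He, Li, and Panigrahi~\cite{CHLP24}, and finally to $m^{1+o(1)}$~\cite{CLP25}.
There is now also an FPRAS for hypergraphs~\cite{Zheng26}.

All of these algorithms depend on the fact that the all-terminal unreliability is
within a factor $n^2$ of the failure probability of a single minimum cut. With
two terminals $s$ and $t$, this is false by an exponential factor, already when
$G$ consists of many parallel $s$--$t$ paths. Karger's method still applies if
the minimum $s$--$t$ cut has the same order as the global minimum
cut~\cite{Karger99}. Without this assumption, Feng, Fu, and Guo~\cite{FFG26}
recently showed that the problem is at least as hard as approximately counting
independent sets in bipartite graphs (\#BIS). In the same paper they gave an
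FPRAS for the complementary quantity, the probability that $s$ and $t$ stay
connected; Chen and Liu~\cite{ChenLiu26} gave a second one. By planar duality,
this settles unreliability when $s$ and $t$ lie on a common face. For terminals
in general position, the \emph{minimum} $s$--$t$ cuts can be counted in planar
and bounded-genus graphs~\cite{BF12,CFN14}, but this determines the
unreliability only in the limit of small failure probabilities. To our
knowledge, no FPRAS was known for the problem of Karp and Luby.

\subsection{Our Contribution}

We give such an FPRAS, in two more general settings. The first allows any fixed
surface and a richer notion of failure. A \emph{$k$-pattern} is a partition of a
set of at most $k$ vertices into at least two blocks. It is \emph{separated} if
no surviving path joins two vertices from different blocks. Throughout, $L$
denotes the input length, graphs may have parallel edges, and probabilities are
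arbitrary rationals in $[0,1]$.

\begin{theorem}\label{thm:surface}
Fix $\gamma\ge0$ and $k\ge2$. Given an undirected graph drawn on a surface of
Euler genus at most $\gamma$, a failure probability for each edge, and a list of
$k$-patterns, there is an FPRAS for the probability that at least one of the
patterns is separated. Its running time is
$(2^{\gamma+k}L)^{O((\gamma+k)^2)}\,\eps^{-O(1)}$.
\end{theorem}

The surface need not be orientable, and for fixed $\gamma$ a drawing can be
found in linear time~\cite{Mohar99}. Multiterminal unreliability is the case
$k=2$, with any number of terminals: fix $s\in K$ and list the patterns
$\{\{s\},\{t\}\}$ for $t\in K\setminus\{s\}$.

Neither parameter can be dropped under the usual assumptions. If the genus is
unrestricted, the problem is \#BIS-hard for $k=2$~\cite{FFG26}. If $k$ is
unrestricted, it is NP-hard in planar graphs. Indeed, when all edges fail with
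probability $p=2^{-3m}$, the pattern whose blocks are the individual terminals is
separated with probability between $p^c$ and $2^mp^c$, where $c$ is the size of
a minimum multiway cut. Computing $c$ is NP-hard in planar
graphs~\cite{Dahlhaus94}.

The second setting is planar, but allows directions and vertex failures.

\begin{theorem}\label{thm:planar}
Given a planar network of directed arcs and undirected edges, a failure
probability for each arc, edge, and vertex, and a list of ordered pairs
$(s_j,t_j)$, there is an FPRAS for the probability that, for some $j$, no path
from $s_j$ to $t_j$ survives.
\end{theorem}

For example, this gives an FPRAS for the probability that a planar digraph stops
being strongly connected under random arc failures.

These results are about polynomial-time approximability. The exponents are
large and we have not tried to reduce them. The theorems do not speed up the
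all-terminal algorithms above, and they do not cover directed networks or vertex
failures on surfaces other than the sphere.

\subsection{Our Techniques}

Duality turns cuts into cycles. In a planar graph, $s$ and $t$ are disconnected
exactly when the failed edges contain a dual cycle that winds around $s$ and not
around $t$. On a surface, a cut may consist of several dual cycles whose
homology classes have a prescribed sum. In both cases we are looking for cycles
with prescribed \emph{labels} in a random subgraph of the dual.

For shortest cycles, the standard way to enforce a label is to pass to a
covering graph whose vertices remember the label accumulated so far. This is how
Erickson and Nayyeri~\cite{EN11} compute minimum cuts on surfaces, following the
homological formulation of Chambers, Erickson, and Nayyeri~\cite{CEN09}. A cycle
with a given label becomes a path between two given vertices of the cover, so
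one would like to run the two-terminal reliability algorithm of~\cite{FFG26}
there. But all copies of an edge must fail together, whereas that algorithm
needs them to be independent.

Making the copies independent can change the answer exponentially. Take labels
in $\F_2$, and a chain of $j$ edges that are each present with probability $1/2$.
At both ends of the chain, and between consecutive edges, insert two parallel
edges that are always present and have labels $0$ and $1$. The chain is
connected with probability $2^{-j}$. In the double cover, each random edge gets
two independent attempts, and the probability rises to $(3/4)^j$.

For undirected graphs we show that likely cycles with nonzero labels, as in this
example, are the only obstruction. Such a label can be factored out of the label
group at a polynomial cost. Once all nonzero labels are unlikely, we explore a
spanning tree in the original graph, lift it to the cover, and split a path at
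its last exit from the lifted tree. Every such exit exhibits two routes with
different labels, and one of the two must be unlikely. A path may have many
exits. However, if the labels lie in $\F_2^r$, then $r$ of the exits suffice to
produce the correct total label, and each remaining exit contributes a small
factor. The total loss is therefore polynomial. Exploration couplings between a
graph and its cover go back to Campanino and Russo~\cite{CR85} and Benjamini and
Schramm~\cite{BS96}, who use them to show that connectivity in the cover is at
least as likely. We need an inequality in the opposite direction. A last-exit
decomposition is also used, for a different purpose, in~\cite{FFG26}.

In a directed graph, two routes with the same ends do not form a cycle, and this
argument breaks down. In the planar case we use instead that a simple cycle
winds at most once. This makes winding twice roughly as unlikely as winding once
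in two independent trials. We then cut a winding path into two parts and a
single arc, and show that each part is confined to a region that contains at
most one copy of every vertex. Inside such a region, it makes no difference
whether the copies are independent.

Both arguments approximate the unreliability within a polynomial factor. Since
the problems are self-reducible, a theorem of Sinclair and Jerrum~\cite{SJ89}
turns this into an FPRAS.

\subsection{Overall Algorithm and Paper Organization}

We say that an algorithm \emph{estimates $z\ge0$ within a factor $R$} if, with
probability at least $3/4$, its output lies in $[z/R,Rz]$. The algorithm has
three components.

\begin{itemize}
\item For undirected graphs on surfaces, we estimate the probability that a
single pattern is separated (Section~\ref{sec:surface}).

\begin{lemma}\label{lem:crude-surface}
In the setting of Theorem~\ref{thm:surface}, the probability that a given
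$k$-pattern is separated can be estimated within a factor $R$ in time $R$, for
some $R=(2^{\gamma+k}L)^{O((\gamma+k)^2)}$.
\end{lemma}

\item For planar networks, we estimate the failure probability of a single pair
(Section~\ref{sec:planar}).

\begin{lemma}\label{lem:crude-planar}
In the setting of Theorem~\ref{thm:planar}, the probability that no path from a
given $s$ to a given $t$ survives can be estimated within a factor $L^{O(1)}$ in
time $L^{O(1)}$.
\end{lemma}

\item Finally, we improve the accuracy. The following is the theorem of Sinclair
and Jerrum~\cite{SJ89}, stated for product distributions. Their proof is
reproduced in this form in Appendix~\ref{sec:proofs}.

\begin{lemma}\label{lem:boost}
Let $\cE$ be an event determined by $M$ independent bits with given
probabilities. Suppose that for every assignment $\sigma$ of positive
probability to a prefix of the bits, $\Pr[\cE\mid\sigma]$ can be estimated
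within a factor $R$ in time $T$. Then a $(1\pm\eps)$-approximation of $\Pr[\cE]$
can be computed, with probability at least $3/4$, in time $\poly(M,R,T,1/\eps)$.
\end{lemma}
\end{itemize}

The main theorems follow from these lemmas.

\begin{proof}[Proof of Theorems~\ref{thm:surface} and~\ref{thm:planar}]
In each theorem, the failure event $\cE$ is a union of at most $L$ events, one
for each pattern or pair. Hence $\Pr[\cE]$ is within a factor $L$ of the largest
of their probabilities. We estimate these by Lemma~\ref{lem:crude-surface} or
Lemma~\ref{lem:crude-planar}, taking medians of repeated runs so that all the
estimates succeed together. Conditioning on the states of some elements only
sets their failure probabilities to $0$ or $1$, which gives another instance on
the same drawing. So Lemma~\ref{lem:boost} applies.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In the auxiliary graphs below, each edge $e$ is \emph{open} with a probability
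$q_e$, independently of the others. Open edges will correspond to failed
elements of the network. We call the vertices of auxiliary graphs \emph{nodes}.

\paragraph{Two-Terminal Reliability.}
We use the following result as a black box. As in~\cite{FFG26}, running times
count arithmetic operations and random draws.

\begin{theorem}[Theorems 1 and 2 of~\cite{FFG26}]\label{thm:ffg}
Given a directed or undirected graph, a rational open probability for each edge,
and two nodes $x,y$, there is an FPRAS for the probability that an open path
leads from $x$ to $y$. Its running time does not depend on the probabilities.
\end{theorem}

\paragraph{Correlation Inequalities.}
An event is \emph{increasing} if opening more edges cannot destroy it.
Increasing events \emph{occur disjointly} if there are pairwise disjoint sets of
open edges, one for each event, such that each set alone guarantees its event.

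\begin{fact}[Harris~\cite{Harris60}; van den Berg and Kesten~\cite{BK85}]
For increasing events $\cE_1,\dots,\cE_j$ on finitely many independent edges,
\[
\Pr[\cE_1,\dots,\cE_j\text{ occur disjointly}]\ \le\ \prod_{i}\Pr[\cE_i]\ \le\
\Pr[\cE_1\cap\dots\cap\cE_j].
\]
\end{fact}

We refer to the left inequality as BK and to the right one as Harris. By taking
limits over finite subgraphs, both also hold in a countable graph for events
that assert the existence of a finite open path.

\paragraph{Independent Copies.}
Suppose each edge $e$ is replaced by several copies, each open with probability
$q_e$. The next lemma is a special case of McDiarmid's clutter percolation
theorem~\cite{McDiarmid81}; its short proof is in Appendix~\ref{sec:proofs}.

\begin{lemma}\label{lem:copies}
Let $\mathcal F$ be a finite family of sets of copies, each containing at most
one copy of any edge. The probability that some member of $\mathcal F$ is
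entirely open is at least as large when all copies are independent as when all
copies of each edge share one state.
\end{lemma}

\section{Undirected Graphs on Surfaces}\label{sec:surface}

This section proves Lemma~\ref{lem:crude-surface}. We first restate separation
as a condition on labels of dual cycles. We then compare the dual with its
cover, and finally give the algorithm.

\subsection{From Cuts to Labeled Cycles}

A \emph{labeled graph} is an undirected graph $D$ in which each edge has a label
$\ell(e)$ in a vector space $\Gamma$ over $\F_2$. The label $\ell(F)$ of an edge
set $F$ is the sum of the labels of its edges. The set $F$ is \emph{even} if
every node has even degree in it, with loops counted twice. The \emph{label
space} of an edge set $\omega$ is the subspace
\[
W(\omega)=\{\ell(F): F\subseteq\omega,\ F\text{ even}\}\subseteq\Gamma .
\]
It can be computed by Gaussian elimination. From now on, $\omega$ denotes the
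random set of open edges.

\begin{lemma}\label{lem:dual}
Given $G$ and a $k$-pattern, we can construct in polynomial time a loopless
labeled graph $D$ with $O(n+m)$ nodes and edges and $\dim\Gamma\le\gamma+k-1$,
open probabilities, and a subspace $U\subseteq\Gamma$, such that the pattern is
separated with probability exactly $\Pr[U\subseteq W(\omega)]$.
\end{lemma}

\begin{proof}
By drawing extra edges that always fail, we may assume that $G$ is connected.
Replacing every face by a disk does not increase the Euler genus, so we may also
assume that the drawing is cellular. Let $f$ be the number of faces, and let
$g=2-n+m-f\le\gamma$. Let $D$ be the dual graph. We identify its edges with
those of $G$, and call an edge open if it fails.

The cycle space of $G$ has dimension $m-n+1$. The face boundaries, taken
modulo~$2$, are the vertex cuts of the connected graph $D$, so they span a
subspace of dimension $f-1$. Choose $g$ elements $C_1,\dots,C_g$ that, together
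with the face boundaries, span the cycle space. Let $t_0,\dots,t_h$ be the
vertices in the pattern, where $h\le k-1$, and let $P_i$ be a path in $G$ from
$t_0$ to $t_i$. The label $\ell(e)\in\F_2^{g+h}$ records which of
$C_1,\dots,C_g,P_1,\dots,P_h$ contain $e$.

An edge set is a (possibly empty) cut of $G$ if and only if it is orthogonal to
the cycle space. Equivalently, it is even in $D$ and the first $g$ coordinates of
its label vanish. If it is the cut of a vertex set $S$ with $t_0\notin S$, the
last $h$ coordinates indicate which $t_i$ lie in $S$. Moreover, this cut is
contained in $\omega$ exactly when $S$ is a union of components of the surviving
graph.

The pattern is separated if and only if, for each block not containing $t_0$,
some union of components contains that block and no other vertex of the pattern.
So we let $U$ be spanned by the indicator vectors of these blocks, each preceded
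by $g$ zeros.

Finally, we subdivide every loop of $D$ into two edges. One inherits the label
and probability of the loop, and the other has label $0$ and is always open.
This does not change $W(\omega)$.
\end{proof}

For the rest of the section, $r\ge1$ is an upper bound on $\dim\Gamma$, and
$N\ge2$ is an upper bound on $|\Gamma|$ and on the numbers of nodes and edges of
$D$.

\subsection{Percolation in the Cover}

For nodes $x,y$ and $a\in\Gamma$, let $B(x,y;a)$ be the probability that some
$F\subseteq\omega$ has label $a$ and has odd degree exactly at $x$ and $y$. When
$x=y$, we require $F$ to be even, so that $B(x,x;a)=\Pr[a\in W(\omega)]$. These
events are increasing. Taking symmetric differences and applying Harris gives
\begin{equation}\label{eq:compose}
B(x,y;a)\,B(y,z;b)\le B(x,z;a+b).
\end{equation}
Also $B(x,y;a)=B(y,x;a)$, and $B(x,y;\ell(e))\ge q_e$ for every edge $e=xy$.

The \emph{cover} of $D$ has a node $(x,c)$ for every node $x$ and every
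$c\in\Gamma$. Each edge $e=xy$ has $|\Gamma|$ copies, joining $(x,c)$ to
$(y,c+\ell(e))$ for $c\in\Gamma$. The copies are open \emph{independently}, each
with probability $q_e$. Let $Z(x,y;a)$ be the probability that an open path
joins $(x,0)$ to $(y,a)$. By symmetry, this is also the probability for $(x,c)$
and $(y,c+a)$.

A trail is a walk that repeats no edge. A trail from $x$ to $y$ with label $a$
lifts to a walk from $(x,0)$ to $(y,a)$ that uses at most one copy of each edge.
So Lemma~\ref{lem:copies} gives
\begin{equation}\label{eq:trail}
\Pr[\omega\text{ contains a trail from $x$ to $y$ with label }a]\le Z(x,y;a).
\end{equation}
Our goal is to bound $Z$ from above in terms of $B$. Call $D$ \emph{reduced} if
\[
\Pr[a\in W(\omega)]\le N^{-14}\qquad\text{for every }a\ne0 .
\]

\begin{lemma}\label{lem:exit}
If $D$ is reduced, there are numbers $C(x,z;b)\ge0$ such that for all $x,y,a$,
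\begin{equation}\label{eq:recur}
Z(x,y;a)\le B(x,y;a)+\sum_{z,b}C(x,z;b)\,Z(z,y;a+b),
\end{equation}
and for all $x,z,b$,
\begin{equation}\label{eq:Cbounds}
C(x,z;b)\le N\cdot B(x,z;b)
\qquad\text{and}\qquad
C(x,z;b)\le N^{-3}\cdot\max_{c\in\Gamma}B(x,z;c).
\end{equation}
\end{lemma}

\begin{proof}
We grow a tree $\cT$ in the cover, starting from $(x,0)$. Call a node $v$ of $D$
\emph{visited} if $\cT$ contains a copy of $v$. While some unexamined edge $e$ of
$D$ has exactly one visited end, take the first such edge in a fixed order, and
examine the copy of $e$ that touches $\cT$. If this copy is open, add it and its
other end to $\cT$.

The tree contains at most one copy of each node, so the copy to be examined is
unique. Each edge of $D$ is examined at most once. Hence the process has the same
law as the corresponding exploration of $\omega$ in $D$. Under this coupling,
$\cT$ projects onto a tree in $\omega$, and $(v,c)\in\cT$ means that the tree path
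from $x$ to $v$ has label $c$. In particular,
$\Pr[(v,c)\in\cT]\le B(x,v;c)$. Define
\[
C(x,z;b)=\sum_{e=wz}q_e\cdot
\Pr\bigl[(w,b+\ell(e))\in\cT,\text{ and }(z,b')\in\cT\text{ for some }b'\ne b\bigr].
\]

To prove~\eqref{eq:recur}, suppose that an open path joins $(x,0)$ to $(y,a)$, but
$(y,a)\notin\cT$. Let the path leave $\cT$ for the last time along a copy
$\tilde e$ of $e=wz$, going from $(w,b+\ell(e))\in\cT$ to $(z,b)\notin\cT$. Every
examined copy is either closed or in $\cT$, so $\tilde e$ was not examined. The
node $z$ must have been visited, since otherwise the process would have examined
$\tilde e$ before stopping. Thus $(z,b')\in\cT$ for some $b'\ne b$. The rest of
the path does not touch $\cT$, so none of its edges was examined. Given the
exploration, the probability that $\tilde e$ is open and that such a continuation
exists is at most $q_e\,Z(z,y;a+b)$. A union bound over $z$, $b$, and $e$
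proves~\eqref{eq:recur}.

The first bound in~\eqref{eq:Cbounds} follows from~\eqref{eq:compose}:
\[
C(x,z;b)\le\sum_{e=wz}q_e\,B(x,w;b+\ell(e))\le N\cdot B(x,z;b).
\]

For the second bound, fix $e=wz$ and $b'\ne b$, and suppose that both
$(w,b+\ell(e))$ and $(z,b')$ lie in $\cT$. Let $(v,c)$ be their last common
ancestor. Then $\omega$ contains three edge-disjoint paths, possibly empty: one
from $x$ to $v$ with label $c$, one from $v$ to $w$ with label $b+\ell(e)+c$, and
one from $v$ to $z$ with label $b'+c$. By BK and~\eqref{eq:compose}, the choice
$(e,b',v,c)$ contributes to $C(x,z;b)$ at most
\[
q_e\,B(x,v;c)\,B(v,w;b+\ell(e)+c)\,B(v,z;b'+c)
\ \le\ B(x,v;c)\cdot B(v,z;b+c)\cdot B(v,z;b'+c).
\]
By~\eqref{eq:compose}, the product of the last two factors is at most
$B(v,v;b+b')$. This is at most $N^{-14}$, because $b+b'\ne0$ and $D$ is reduced.
So the smaller of these two factors is at most $N^{-7}$. The larger one,
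multiplied by $B(x,v;c)$, is at most $\max_{c'}B(x,z;c')$. There are at most
$N^4$ choices of $(e,b',v,c)$, which gives the second bound.
\end{proof}

The first bound in~\eqref{eq:Cbounds} preserves the label but loses a factor. The
second gains a factor but may change the label. The next lemma uses the first
bound at most $r$ times.

\begin{lemma}\label{lem:compare}
If $D$ is reduced, then $Z(x,y;a)\le 2N^{4r}\cdot B(x,y;a)$ for all $x,y,a$.
\end{lemma}

\begin{proof}
Substitute~\eqref{eq:recur} into itself repeatedly. There are at most $N^2$ pairs
$(z,b)$, and $C\le N^{-3}$. So the remainder after $j$ substitutions is at most
$N^{-j}$, which tends to $0$. Writing $z_0=x$, we obtain
\begin{equation}\label{eq:series}
Z(x,y;a)\le\sum_{j\ge0}\ \sum_{\substack{z_1,\dots,z_j\\ b_1,\dots,b_j}}
\Bigl(\prod_{i=1}^{j}C(z_{i-1},z_i;b_i)\Bigr)\,B(z_j,y;a+b_1+\dots+b_j).
\end{equation}
Fix one term. Let $b_i^*$ maximize $B(z_{i-1},z_i;\cdot)$, and put
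$d_i=b_i+b_i^*$. The vector $d_1+\dots+d_j$ lies in the span of the $d_i$, which
has dimension at most $r$. Hence it equals $\sum_{i\in I}d_i$ for some set $I$
with $|I|\le r$. Then $\sum_{i\notin I}d_i=0$, so replacing $b_i$ by $b_i^*$ for
all $i\notin I$ leaves $b_1+\dots+b_j$ unchanged.

Apply the first bound in~\eqref{eq:Cbounds} for $i\in I$, and the second for
$i\notin I$. The resulting values of $B$ belong to consecutive pairs of nodes
from $x$ to $y$, and their labels sum to $a$. By~\eqref{eq:compose}, the term is
at most
\[
N^{|I|}\,N^{-3(j-|I|)}\,B(x,y;a)\le N^{4r-3j}\,B(x,y;a).
\]
There are at most $N^{2j}$ terms for each $j$, and $\sum_{j\ge0}N^{-j}\le2$.
\end{proof}

\subsection{Algorithm for Estimating the Separation Probability}

We want to estimate $\beta=\Pr[U\subseteq W(\omega)]$. The algorithm has two steps.

\paragraph{Step 1: Removing Likely Labels.}
By sampling $\omega$, estimate $\Pr[a\in W(\omega)]$ for each $a\ne0$ to additive
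error $N^{-14}/4$. If every estimate is below $3N^{-14}/4$, then $D$ is reduced,
and we go to Step~2. Otherwise, we have found $a\ne0$ with
$\Pr[a\in W(\omega)]\ge N^{-14}/2\ge N^{-15}$. Replace $\Gamma$ by
$\Gamma/\langle a\rangle$, replace the labels and $U$ by their images, and repeat.
The numbers $r$ and $N$ keep their original values.

\begin{lemma}\label{lem:quotient}
Suppose all the estimates in Step 1 are accurate, and let $\beta'$ be the value
of $\Pr[U\subseteq W(\omega)]$ after this step. Then
$\beta\le\beta'\le N^{15r}\beta$.
\end{lemma}

\begin{proof}
Passing to $\Gamma/\langle a\rangle$ replaces the event $U\subseteq W(\omega)$ by
the larger increasing event $U\subseteq W(\omega)+\langle a\rangle$. The new event
and the event $a\in W(\omega)$ together imply the old one. By Harris, the
probability grows by a factor of at most $N^{15}$. The dimension drops in each
round, so this happens at most $r$ times.
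\end{proof}

\paragraph{Step 2: Maximizing over Skeletons.}
A \emph{skeleton} is a list of $3r$ triples $(x_i,y_i,a_i)$, where $x_i,y_i$ are
nodes of $D$ and $a_i\in\Gamma$. We view it as a labeled graph with an edge or
loop $x_iy_i$ of label $a_i$ for each $i$. It is \emph{admissible} if the label
space of this graph contains $U$. There are at most $N^{9r}$ skeletons. Define
\[
\Lambda=\max_{\text{admissible skeletons}}\ \prod_{i=1}^{3r}Z(x_i,y_i;a_i).
\]
The algorithm estimates every value of $Z$ within a factor $2$, by applying
Theorem~\ref{thm:ffg} to the cover. It then evaluates this maximum using the
estimates, and outputs the result.

\begin{lemma}\label{lem:skeleton}
If $D$ is reduced, then
$(2N^{4r})^{-3r}\Lambda\le\Pr[U\subseteq W(\omega)]\le N^{9r}\Lambda$.
\end{lemma}

\begin{proof}
For the lower bound, fix an admissible skeleton. Suppose that for each $i$ there
is a set $F_i\subseteq\omega$ as in the definition of $B(x_i,y_i;a_i)$. If $I$
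indexes an even set of skeleton edges, then the symmetric difference of the $F_i$
for $i\in I$ is even in $D$ and has the same label. So $U\subseteq W(\omega)$.
Harris gives $\Pr[U\subseteq W(\omega)]\ge\prod_iB(x_i,y_i;a_i)$, and we apply
Lemma~\ref{lem:compare} to each factor.

For the upper bound, suppose $U\subseteq W(\omega)$, and let $\omega'\subseteq\omega$
be minimal with $U\subseteq W(\omega')$. No nonempty even set $F\subseteq\omega'$ has
label $0$. Otherwise, we could delete any edge $e\in F$, since an even set
containing $e$ can be replaced by its symmetric difference with $F$. Hence $\ell$
is injective on the cycle space of $\omega'$, and this space has dimension at
most $r$. By minimality, $\omega'$ also has no bridges.

Consider a component of $\omega'$ whose cycle space has dimension $c\ge1$. If
$c=1$, it is a single cycle. If $c\ge2$, suppressing its nodes of degree two gives
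a graph of minimum degree at least three, which has at most $3(c-1)$ edges. Thus
$\omega'$ splits into at most $3r$ edge-disjoint trails, such that each even subset
of $\omega'$ is a union of some of them. The ends and labels of these trails,
padded with triples $(x,x,0)$, form an admissible skeleton. By BK
and~\eqref{eq:trail}, a fixed skeleton is realized by edge-disjoint open trails
with probability at most $\prod_iZ(x_i,y_i;a_i)\le\Lambda$. A union bound over
skeletons completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crude-surface}]
Apply Lemma~\ref{lem:dual}, with $r=\gamma+k-1$ and $N=O(2^rL)$, and run the two
steps. With $N^{O(1)}$ samples and calls to Theorem~\ref{thm:ffg}, all the
estimates are accurate together with probability at least $3/4$. The output is
then within a factor $2^{3r}$ of $\Lambda$. By Lemmas~\ref{lem:quotient}
and~\ref{lem:skeleton}, it is within a factor $N^{O(r^2)}$ of $\beta$. The running
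time is $N^{O(r)}$.
\end{proof}

\section{Directed Planar Networks}\label{sec:planar}

This section proves Lemma~\ref{lem:crude-planar}. Labels are now integers. We
call the directed edges of auxiliary graphs \emph{darts}. The label of a
directed walk is the sum of the labels of its darts.

\subsection{From Cuts to Winding Cycles}

We begin with some simplifications. We may assume that $s\ne t$, and that $s$
and $t$ never fail. Indeed, the probability we want is within a factor $3$ of the
largest of three numbers: the failure probabilities of $s$ and of $t$, and the
probability that no path survives given that both of them survive.

We replace each undirected edge by two opposite arcs that fail independently,
each with the probability of the edge. This does not change the probability that
$s$ reaches $t$~\cite{Ball80,McDiarmid81}, because a search from $s$ examines
each edge in at most one direction. Finally, we delete loops, and add arcs that
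always fail until the underlying graph is connected. We draw $G$ on the sphere.

\begin{lemma}\label{lem:winding}
We can construct in polynomial time a digraph $D$ of size $O(n+m)$, with open
probabilities and dart labels in $\{-1,0,1\}$, such that:
\begin{enumerate}
\item every simple directed cycle of $D$ has label at most $1$; and
\item the probability that no path from $s$ to $t$ survives in $G$ equals the
probability that $D$ has an open closed walk with positive label.
\end{enumerate}
\end{lemma}

\begin{proof}
First draw a plane graph $H$ as follows. It has a node inside each face of $G$,
and a node at each vertex $v\notin\{s,t\}$. For each arc $e$ of $G$, a link joins
the nodes of the faces on the two sides of $e$, crossing $e$ once. For each corner
of a face at a vertex $v\notin\{s,t\}$, a link joins the node of that face to $v$.

To obtain $D$, replace the link crossing $e$ by two opposite darts. The dart that
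has the tail of $e$ on its left is open exactly when $e$ fails. The other is
always open. Split each node $v$ into $v_{\rm in}$ and $v_{\rm out}$, with a dart
$v_{\rm in}\to v_{\rm out}$ that is open exactly when $v$ fails. Each corner link
at $v$ becomes a dart into $v_{\rm in}$ and a dart out of $v_{\rm out}$, both always
open. The darts are open independently.

The points $s$ and $t$ lie in faces of $H$. Choose a curve from $s$ to $t$ that
avoids the nodes of $H$ and crosses each link at most once. A dart has label $1$
if the curve crosses it from left to right, label $-1$ if from right to left, and
label $0$ otherwise. A simple directed cycle of $D$ either runs back and forth
along one link, in which case its label is $0$, or traces a simple closed curve.
In the second case its label lies in $\{-1,0,1\}$, and equals $1$ exactly when $s$
is on its left and $t$ is on its right. This proves the first property.

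Suppose that $D$ has an open closed walk with positive label. Then it has an open
simple cycle with label $1$. Any path from $s$ to $t$ in $G$ either passes through
a vertex on this cycle, or crosses the cycle from left to right along an arc. In
both cases the path uses a failed element.

Conversely, suppose the set $S$ of vertices reached from $s$ by surviving paths
does not contain $t$. Let $T$ be the component of $t$ in the underlying graph of
$G-S$. Both $T$ and $V\setminus T$ are connected in the underlying graph. So the
links crossing the arcs between them form a simple cycle. Orient it with $T$ on
its right; its label is then $1$. Its darts across arcs that leave $T$ are always
open. An arc $e$ that enters $T$ has its tail in $S$, so either $e$ or its head $v$
has failed. If $e$ has failed, its dart is open. Otherwise $v\notin\{s,t\}$, and we
replace the dart by the open detour through $v$ along the two corners beside $e$.
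The dart and the detour enclose a region containing neither $s$ nor $t$, so the
label does not change. We obtain an open closed walk with label $1$.
\end{proof}

Let $\beta$ be the probability that $D$ has an open closed walk with positive
label. Let $N\ge10$ be an upper bound on the numbers of nodes and darts of $D$.

\subsection{Winding Twice Is Unlikely}

The \emph{cover} of $D$ has nodes $(x,i)$ for $i\in\mathbb Z$; we say that $(x,i)$
lies on \emph{sheet} $i$. Each dart $e$ from $x$ to $y$ has copies
$(x,i)\to(y,i+\ell(e))$, which are open independently with probability $q_e$. For
a cover node $u=(x,i)$, write $u+j$ for $(x,i+j)$. Let $Z(u,v)$ be the probability
of an open path from $u$ to $v$. By symmetry and Harris,
\begin{equation}\label{eq:Zprops}
Z(u+j,v+j)=Z(u,v)\qquad\text{and}\qquad Z(u,v)\,Z(v,w)\le Z(u,w).
\end{equation}
Paths in the cover are taken to be simple. A \emph{climb} is a path from some $u$
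to $u+j$, where $j\ge1$. Define
\begin{align*}
\zeta&=\sup_{u,\ j\ge1}Z(u,u+j),\\
\zeta_0&=\max_{x,\ 1\le j\le N}\Pr\bigl[\text{an open path leads from $(x,0)$ to
$(x,j)$ within sheets }[-N,N]\bigr].
\end{align*}
The algorithm will estimate $\zeta_0$, while $\zeta$ is more convenient in the
analysis. Clearly $\zeta_0\le\zeta$.

\begin{fact}\label{fact:climb}
A path that starts on sheet $i$ and ends on sheet $i+N$ contains a climb that
stays within sheets $[i,i+N]$. There are at most $N^3$ possible pairs of ends for
such a climb.
\end{fact}

\begin{proof}
Keep the part of the path that ends at its first visit to sheet $i+N$ and starts
at the last visit to sheet $i$ before that. Each dart changes the sheet by at most
one. So this part stays within $[i,i+N]$, and makes its first visits to these $N+1$
sheets in increasing order. Two of the first visits are copies of the same node,
and the path between them is a climb. The number of pairs of ends is at most
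$N\binom{N+1}{2}\le N^3$.
\end{proof}

Call a path \emph{tame} if it stays within sheets $[-2N,2N]$.

\begin{lemma}\label{lem:twice}
We have $\zeta\le N^4\zeta_0$. Moreover, for every $u$ on sheet $0$:
\begin{enumerate}
\item for $j\ge1$, an open path from $u$ to $u+j$ that is not tame exists with
probability at most $2N^6\zeta^2$; and
\item for $j\ge2$, we have $Z(u,u+j)\le N^7\zeta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a path from $u$ to $u+j$, where $j\ge1$. If it leaves sheets $[-N,N]$, it
has a subpath from sheet $0$ to sheet $N$, or from sheet $-N$ to sheet $0$. By
Fact~\ref{fact:climb}, it then contains a climb within $[0,N]$ or within $[-N,0]$.
For fixed ends, such a climb is open with probability at most $\zeta_0$. Hence
$Z(u,u+j)\le(1+2N^3)\zeta_0\le N^4\zeta_0$.

If the path is not tame, it passes in order through sheets $0,N,2N$, or through
sheets $-2N,-N,0$. Applying Fact~\ref{fact:climb} twice gives two climbs with no
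common dart. By BK and a union bound over their ends, this has probability at most
$2(N^3\zeta)^2$. This proves the first item.

Now let $j\ge2$, and consider a tame path. Its projection to $D$ is a closed walk
with positive label. Let $Q$ be a shortest contiguous closed subwalk with positive
label. Remove the last dart of $Q$, erase the loops from the remaining walk, and
put the last dart back. This decomposes $Q$ into one simple cycle and some shorter
contiguous closed subwalks. The latter have labels at most $0$ by the choice of
$Q$, and the cycle has label at most $1$. So $Q$ has label exactly $1$.

Thus the tame path consists of three paths with no common dart: from $u$ to some
$v$, from $v$ to $v+1$, and from $v+1$ to $u+j$. By BK and~\eqref{eq:Zprops}, for
fixed $v$ this has probability at most
\[
Z(u,v)\,Z(v,v+1)\,Z(v,u+j-1)\le\zeta\cdot Z(u,u+j-1)\le\zeta^2 .
\]
There are at most $5N^2$ choices of $v$. Together with the first item, we get
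$Z(u,u+j)\le(2N^6+5N^2)\zeta^2\le N^7\zeta^2$.
\end{proof}

\subsection{Returning from the Cover}

The next lemma gives a condition under which the independence of copies gains at
most a factor $2$.

\begin{lemma}\label{lem:descend}
Let $a=(x,i)$ and $b=(y,i')$ be cover nodes such that
\[
Z(a,b+j)<\frac{Z(a,b)^2}{4N^2}\qquad\text{for every }j\ge1 .
\]
Then, with probability at least $Z(a,b)/2$, the digraph $D$ has an open walk from
$x$ to $y$ with label $i'-i$.
\end{lemma}

\begin{proof}
Call a cover node $c$ \emph{useful} if $Z(a,c)Z(c,b)\ge Z(a,b)/(2N)$. The nodes $a$
and $b$ are useful. If both $c$ and $c+j$ were useful for some $j\ge1$, then
by~\eqref{eq:Zprops},
\[
\frac{Z(a,b)^2}{4N^2}\le Z(a,c)\,Z(c,b)\,Z(a,c+j)\,Z(c+j,b)
\le Z(a,c+j)\,Z(c,b)\le Z(a,b+j),
\]
contrary to the assumption. So each node of $D$ has at most one useful copy, and
at most $N$ darts of the cover start at useful nodes.

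If a path from $a$ to $b$ leaves the set of useful nodes, its first non-useful node
$c$ is the head of one of these darts. By BK, an open path from $a$ to $b$ through
$c$ exists with probability at most $Z(a,c)Z(c,b)<Z(a,b)/(2N)$. Hence, with
probability at least $Z(a,b)/2$, some open path from $a$ to $b$ uses only useful
nodes. The subgraph induced by the useful nodes contains at most one copy of each
dart. Its darts therefore have the same joint law as the corresponding darts of
$D$, and the path projects to a walk with label $i'-i$.
\end{proof}

\begin{lemma}\label{lem:small}
If $\zeta\le N^{-32}$, then $\beta\ge\zeta/N^4$.
\end{lemma}

\begin{proof}
Assume $\zeta>0$. By Lemma~\ref{lem:twice}, $Z(u,u+j)\le\zeta/2$ whenever $j\ge2$.
So $\zeta=Z(u,u+1)$ for some $u$ on sheet $0$. By the same lemma, a tame open path
from $u$ to $u+1$ exists with probability at least $\zeta-2N^6\zeta^2\ge\zeta/2$.

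Let $S=\{v: Z(u,v)\ge\sqrt\zeta\}$. Then $u\in S$ and $u+1\notin S$, so such a path
uses a dart from some $v\in S$ to some $w\notin S$. At most $5N^2$ darts lie within
sheets $[-2N,2N]$. By BK and a union bound, one of these darts, with open
probability $q$, satisfies
\begin{equation}\label{eq:split}
Z(u,v)\cdot q\cdot Z(w,u+1)\ \ge\ \frac{\zeta}{10N^2}\ \ge\ \frac{\zeta}{N^3}.
\end{equation}
We have $Z(u,v)\ge\sqrt\zeta$. Also $Z(u,v)\,q\le Z(u,w)<\sqrt\zeta$,
so~\eqref{eq:split} gives $Z(w,u+1)\ge\sqrt\zeta/N^3$.

Let $(a,b)$ be either $(u,v)$ or $(w,u+1)$, and let $j\ge1$. Replace the factor
$Z(a,b)$ on the left of~\eqref{eq:split} by $Z(a,b+j)$. By~\eqref{eq:Zprops}, the
resulting product is at most $Z(u,u+1+j)$, which is at most $N^7\zeta^2$ by
Lemma~\ref{lem:twice}. Dividing by~\eqref{eq:split}, and using
$Z(a,b)\ge\sqrt\zeta/N^3$, we get
\[
Z(a,b+j)\le N^{10}\zeta\cdot Z(a,b)\le N^{13}\sqrt\zeta\cdot Z(a,b)^2
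<\frac{Z(a,b)^2}{4N^2}.
\]
So Lemma~\ref{lem:descend} applies to both pairs. The two walks that it provides
in $D$, joined by the projection of the dart $v\to w$, form a closed walk with
label $1$. By Harris and~\eqref{eq:split}, $\beta\ge\zeta/(4N^3)\ge\zeta/N^4$.
\end{proof}

\begin{lemma}\label{lem:sandwich}
For all open probabilities, $N^{-40}\zeta_0\le\beta\le N\zeta_0$.
\end{lemma}

\begin{proof}
An open closed walk with positive label contains an open simple cycle with label
$1$. Such a cycle through $x$ lifts to a path from $(x,0)$ to $(x,1)$ within sheets
$[-N,N]$ that uses at most one copy of each dart. Lemma~\ref{lem:copies} and a
union bound over $x$ give $\beta\le N\zeta_0$.

If $\zeta_0\le N^{-36}$, then $\zeta\le N^{-32}$ by Lemma~\ref{lem:twice}, and
Lemma~\ref{lem:small} gives $\beta\ge\zeta_0/N^4$. Otherwise, multiply every open
probability by a common factor $\lambda\in[0,1]$. Since $\zeta_0$ is a maximum of
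finitely many polynomials in $\lambda$, it is continuous, and it vanishes at
$\lambda=0$. Choose $\lambda$ so that $\zeta_0=N^{-36}$. The first case uses only
the conditions on the labels, so it applies and gives $\beta\ge N^{-40}$ at this
$\lambda$. As $\beta$ is nondecreasing in $\lambda$, the original instance has
$\beta\ge N^{-40}\ge N^{-40}\zeta_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crude-planar}]
Construct $D$ by Lemma~\ref{lem:winding}. The number $\zeta_0$ is the maximum of at
most $N^2$ two-terminal reliabilities in a digraph with $O(N^2)$ nodes and darts.
By Theorem~\ref{thm:ffg}, we can estimate it within a factor $2$ in polynomial
time. By Lemma~\ref{lem:sandwich}, this estimates $\beta$ within a factor
$2N^{40}$.
\end{proof}

\section{Conclusion}

Multiterminal unreliability, which is \#BIS-hard in general graphs, has an FPRAS
on every fixed surface and for all failure probabilities. In the plane, the same
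holds with directed arcs and vertex failures. Both proofs show that treating the
copies of a dual edge as independent costs only a polynomial factor in the right
cover.

Three questions remain. The first is to handle directed networks on surfaces of
positive genus, where the labels form a group $\mathbb Z^r$ and neither of our two
arguments applies. The second is the running time. We do not know whether the
genus can be removed from the exponent for two terminals, or whether the planar
problem admits running times close to those for the all-terminal
problem~\cite{CHLP24,CLP25}. The third is whether two-terminal unreliability has
an FPRAS on every class of graphs that excludes a fixed minor.

\appendix
\section{Additional Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:boost}}

For an assignment $\sigma$ to a prefix of the bits, let
$z(\sigma)=\Pr[\sigma\wedge\cE]$. The hypothesis gives an estimate $c(\sigma)$ of
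$z(\sigma)$ within a factor $R$. For a complete assignment we can take
$c(\sigma)=z(\sigma)$, since $\Pr[\cE\mid\sigma]$ is then $0$ or $1$. We compute
each estimate once, when it is first needed, and store it. We also repeat the
computation and take a median, so that the polynomially many estimates used below
are all correct with probability at least $0.99$. By coupling with an execution in
which wrong estimates are corrected, we may analyze the algorithm as if every
estimate were correct. If $z(\varnothing)=0$, we output $0$.

\paragraph{Sampling.}
The prefixes with $z(\sigma)>0$ form a tree of depth $M$. Give the edge from
$\sigma$ to its parent the weight $c(\sigma)$. Consider the random walk that stays
put with probability $1/2$, and otherwise follows an incident edge with
probability proportional to its weight. Its stationary distribution $\pi$ is
proportional to weighted degree. The \emph{volume} of a set is the sum of its
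weighted degrees.

On each level, the values of $z$ at the descendants of $\sigma$ sum to $z(\sigma)$.
So the subtree rooted at $\sigma$ has volume at most $2MR\,z(\sigma)$, which is at
most $2MR^2c(\sigma)$. A set $S$ that avoids the root is covered by the subtrees of
those $\sigma\in S$ whose parents lie outside $S$. Hence the edges leaving $S$ have
total weight at least $\operatorname{vol}(S)/(2MR^2)$. One side of every cut avoids
the root, so the walk has conductance $\Phi\ge1/(4MR^2)$. Also,
$\pi(\text{root})\ge1/(2MR^2)$.

After $j$ steps from the root, the total variation distance from $\pi$ is at most
$\pi(\text{root})^{-1/2}(1-\Phi^2/2)^j$, by the conductance bound of~\cite{SJ89}.
The leaves have total stationary mass at least $1/(2MR)$, and the mass of a leaf
$\sigma$ is proportional to $z(\sigma)$. We therefore repeat the walk until it ends
at a leaf. This samples the bits conditioned on $\cE$, within total variation
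distance $\delta$, in time $\poly(M,R,T,\log(1/\delta))$. The same procedure applies
below any prefix $\sigma$ with $z(\sigma)>0$.

\paragraph{Counting.}
Let $\sigma_0$ be empty. Given $\sigma_{i-1}$, draw samples conditioned on
$\sigma_{i-1}\wedge\cE$, and extend $\sigma_{i-1}$ to $\sigma_i$ by the more frequent
value of the next bit. With high probability,
$\rho_i=\Pr[\sigma_i\mid\sigma_{i-1}\wedge\cE]$ is at least $1/4$. So
$\poly(M,1/\eps)$ further samples estimate $\rho_i$ within a factor
$1\pm\eps/(4M)$. The complete assignment $\sigma_M$ satisfies $\cE$, and hence
\[
\Pr[\cE]=\frac{\Pr[\sigma_M]}{\rho_1\rho_2\cdots\rho_M}.
\]
Substituting the estimates gives a $(1\pm\eps)$-approximation. \qed

\subsection{Proof of Lemma~\ref{lem:copies}}

Start with all copies of each edge sharing one state, and make the copies
independent for one edge $e$ at a time. Fix the states of the copies of all other
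edges. Each member of $\mathcal F$ contains at most one copy of $e$. So the event
that some member is entirely open now always holds, or never holds, or holds
exactly when at least one copy in a certain nonempty set of copies of $e$ is open.
In the last case, its probability is $q_e$ when the copies share a state, and at
least $q_e$ when they are independent. Thus no step decreases the probability. \qed

\end{document}
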